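\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\MC}{\mathbf{H}}
\newcommand{\man}{\mathrm{man}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\dv}{div}

\title[Cycles in groups and 3-manifolds representing them]{Three-dimensional cycles in groups and\\ the volume of 3-manifolds representing them}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare the $\ell^1$-seminorm of a homology class with the simplicial volume of the manifolds representing its multiples. The two resulting seminorms are known to agree in every degree except three. We prove that they differ in degree three, and that the supremum of their ratio is $v_8/v_3\approx3.61$, the ratio of the volumes of the regular ideal octahedron and tetrahedron. We deduce a negative answer to a question of Liechti and March\'e on overcommuting pairs. The main step is an Agol--Storm--Thurston inequality for compressible surfaces.
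\end{abstract}

\maketitle

\section{Introduction}

The size of a homology class $\alpha\in H_n(Z,\R)$ of a space or a group can be measured in two ways. Gromov's seminorm $\|\alpha\|_1$ is the infimum of the $\ell^1$-norms of the cycles representing $\alpha$, see \cite{Gr}. For the fundamental class of a manifold $M$, this is the simplicial volume $\|M\|$. The \emph{manifold seminorm} is
$$\|\alpha\|_{\man}=\inf\Big\{\sum_i|\lambda_i|\,\|M_i\|,\ \ \alpha=\sum_i\lambda_i(f_i)_*[M_i]\Big\},$$
where the $f_i:M_i\to Z$ are maps from closed oriented $n$-manifolds. Clearly $\|\alpha\|_1\le\|\alpha\|_{\man}$, and the problem is to know how much it costs to turn a cycle into a manifold.

Crowley and L\"oh proved that the two seminorms are equal when $n\ne3$, see \cite{CL}. For $n=3$, Lafont and Pittet \cite{LP} used Gaifullin's desingularization to prove $\delta_3\|\alpha\|_{\man}\le\|\alpha\|_1$ with $\delta_3\approx0.0115$. To our knowledge, it has remained open whether the seminorms are equal in this degree. We show that they are not, and we find the optimal constant. Let $v_3=1.0149\ldots$ and $v_8=3.6638\ldots$ be the volumes of the regular ideal tetrahedron and octahedron.

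\begin{theorem}\label{T1}
Every class $\alpha\in H_3(Z,\R)$ satisfies
$$\|\alpha\|_1\le\|\alpha\|_{\man}\le\frac{v_8}{v_3}\|\alpha\|_1.$$
For every $\epsilon>0$, there are a torsion-free hyperbolic group $G$ and a class $\alpha\in H_3(G,\Z)$ with $\|\alpha\|_{\man}>(v_8/v_3-\epsilon)\|\alpha\|_1$.
\end{theorem}

Liechti and March\'e met a relative form of this problem in \cite{LM}. Two elements $g,h$ of a group $G$ \emph{overcommute} if there are a compact oriented 3-manifold $M$ with $\partial M=S^1\times S^1$ and a morphism $\pi_1(M)\to G$ sending the two boundary circles to $g$ and $h$. Such an $M$ is called an overcommuting manifold. The simplicial volume $\|[g,h]\|$ of the pair is the limit, as $\epsilon\to0$, of the infimal norm of a real 3-chain in $BG$ bounding the image of a fundamental cycle of the torus of norm at most $\epsilon$. They observe that $\|[g,h]\|\le\|M\|$ and ask whether some $M$ always gives equality. The answer is negative, even approximately.

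\begin{theorem}\label{T2}
For every $\epsilon>0$, there is an overcommuting pair $(g,h)$ with $\|[g,h]\|>0$ such that all its overcommuting manifolds satisfy
$$\|M\|\ge(v_8/v_3-\epsilon)\,\|[g,h]\|.$$
\end{theorem}

Both lower bounds come from a statement on hyperbolic volume. Let $W$ be a compact connected oriented hyperbolic 3-manifold with non-empty totally geodesic boundary. Its \emph{cone-off} $P$ is the pseudomanifold obtained by coning off each boundary component. We write $\sys$ for the length of a shortest closed geodesic.

\begin{theorem}\label{T3}
For every $\epsilon>0$, there is a constant $S_0$ with the following property. Suppose that $\partial W$ has an embedded collar of width $\omega$ and that $\sinh(\omega)\sys(\partial W)\ge S_0$. Then, for every closed oriented 3-manifold $M$ and every map $f:M\to P$,
$$v_3\|M\|\ge(1-\epsilon)\,|\deg f|\,\vol(W).$$
\end{theorem}

In particular, every closed oriented 3-manifold $M$ containing $W$ satisfies $v_3\|M\|\ge(1-\epsilon)\vol(W)$. For instance, one may fill $W$ with handlebodies in any way. Agol, Storm and Thurston \cite{AST} proved this inequality with $\epsilon=0$ when $M$ is hyperbolic and $\partial W$ is incompressible in $M$. Theorem \ref{T3} can also be seen as a higher genus analogue of the Dehn filling estimate of Futer, Kalfagianni and Purcell \cite{FKP}.

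The proof in \cite{AST} makes the surface minimal and then applies Perelman's work to a double. In our setting, the preimage of $\partial W$ is compressible and may disappear when its area is minimized. We minimize instead a discrete total variation of maps to the universal cover of $P$, in which the cones are treated as deep horoballs. At a typical depth, the level sets are almost minimal outside a small fraction of $M$, and this turns out to be enough.

\medskip
{\bf Plan of the paper.} Section 2 contains the upper bound of Theorem \ref{T1}. In Section 3 we study the geometry of $P$, and in Section 4 we solve the minimization problem. We cut $M$ in Section 5 and estimate the volume of the result in Section 6, which proves Theorem \ref{T3}. The examples for Theorems \ref{T1} and \ref{T2} are given in Section 7.

\section{Representing cycles with octahedra}

The following argument combines a covering trick in the spirit of Gaifullin \cite{Ga} with the octahedral structure of \cite{CFMP}. We recall that Dehn filling does not increase simplicial volume, see \cite[Chap.~6]{Th}.

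\begin{proposition}\label{upper}
For all $\alpha\in H_3(Z,\R)$ we have $v_3\|\alpha\|_{\man}\le v_8\|\alpha\|_1$.
\end{proposition}

\begin{proof}
We may suppose that $Z$ is path-connected and only use simplices whose vertices are at the base point. The cycles with given support and signs form a rational cone on which the norm is linear. Hence it suffices to prove $v_3\|\alpha\|_{\man}\le v_8n$ when $\alpha$ is represented by $\sum_{j=1}^n\epsilon_j\sigma_j$ with $\epsilon_j=\pm1$.

Pair off the faces which cancel in the boundary of this cycle. Let $\mathcal F$ be the set of the $24n$ pairs $\phi$ formed by an index $j$ and a bijective colouring of the vertices of $\sigma_j$ by $0,1,2,3$. Let $\epsilon(\phi)$ be $\epsilon_j$ times the signature of the colouring. Crossing the face opposite to the colour $i$, and keeping the colours of this face, defines an involution $s_i$ of $\mathcal F$ which reverses $\epsilon$. Let $Q$ be the finite group generated by the $s_i$. In $Q\times\Delta^3$, glue $q$ to $s_iq$ along the $i$-th face. This gives an oriented pseudomanifold $Y$, singular only at its vertices. Each $\phi$ defines a map $f_\phi:Y\to Z$ sending the simplex $q$ to the coloured simplex $q\phi$, and
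$$\sum_{\epsilon(\phi)=1}\big((f_\phi)_*[Y]-(f_{s_0\phi})_*[Y]\big)=24|Q|\,\alpha.$$

Remove small neighbourhoods of the vertices of $Y$ and let $M$ be the double of the result. Each of the $12n$ terms above is represented by $M$: send the doubling surface to the base point, and use $f_\phi$ on one half and $f_{s_0\phi}$ on the other. A truncated tetrahedron deprived of its six original edges is an ideal octahedron. Hence the complement in $M$ of the doubled edges of $Y$ consists of $2|Q|$ ideal octahedra, four around each edge. Taking them regular gives a complete hyperbolic structure, so $v_3\|M\|\le2|Q|v_8$ and the result follows.
\end{proof}

\section{Coning off the boundary}

\subsection{A negatively curved metric}
Set $b=\frac12\sinh\omega$ and $S=b\sys(\partial W)$, and suppose $S\ge2\pi$. Negatively curved metrics on $P$ were constructed in \cite{MS,KM}. We use the following variant. Choose $t_0$ with $b<\cosh(\omega)/(\omega-t_0)<\sinh\omega$. There is then a smooth function $k$ on $[t_0,\omega]$, equal to $b\sinh(t-t_0)$ near $t_0$ and to $\cosh t$ near $\omega$, with $k''>0$ on $(t_0,\omega]$. Replace the collar by the warped product $dt^2+k(t)^2g_{\partial W}$. The curvature is negative, and near a cone point we see the hyperbolic cone over a negatively curved surface of systole at least $S$. Hence the universal cover $X$ of $P$ is $\mathrm{CAT}(-c)$ for some $c>0$, see \cite[II.3.14 and II.4.1]{BH}. In particular $P$ is aspherical and $G=\pi_1(P)$ is torsion-free and hyperbolic. Bounded cohomology surjects onto $H^3(G,\R)$ by \cite{Min}, so $\|[P]\|_1>0$.

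Set $\Gamma=\pi_1(W)$. Coning off in the same way the boundary planes of the universal cover $\widetilde W$ gives a $\mathrm{CAT}(0)$ space $\widehat X$ with an action of $\Gamma$. The natural map $\widehat X\to X$ is a Riemannian covering away from the cone points, and is the universal covering on each link.

\subsection{Labels}
The letters $v,w$ denote cone points of $X$. Let $L_v$ be the link of $v$, with its Riemannian distance, and let $\pr_v(w)\in L_v$ be the direction of the segment $[v,w]$. The next definition is modelled on the projections of \cite{BBF} and the horoballs of \cite{GM}.

\begin{definition}
A \emph{label} is a triple $a=(v_a,\xi_a,s_a)$ formed by a cone point, a direction $\xi_a\in L_{v_a}$ and a number $s_a\ge0$. Its \emph{projection} and \emph{depth} at $v$ are
$$(\pr_v(a),s_v(a))=\begin{cases}(\xi_a,s_a)&\text{if }v=v_a,\\(\pr_v(v_a),0)&\text{otherwise.}\end{cases}$$
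We write $d_v(\cdot,\cdot)$ for the distance between two projections to $L_v$, and we set
\begin{align*}
\delta_v(a,b)&=\max\{s_v(a),\,s_v(b),\,\log_2(d_v(a,b)/4\pi)\},\\
D(a,b)&=\textstyle\sum_v\big(2\delta_v(a,b)-s_v(a)-s_v(b)\big).
\end{align*}
\end{definition}

We have $\delta_v(a,c)\le\max\{\delta_v(a,b),\delta_v(b,c)\}+1$. A broken geodesic with angle at least $\pi$ is a geodesic. This gives the following facts for $v\ne w$, which we use constantly.
\begin{enumerate}
\item[(a)] If $d_v(a,w)\ge\pi$ then $v\in[v_a,w]$. If $d_v(a,b)\ge\pi$ or $\delta_v(a,b)>0$ then $v\in[v_a,v_b]$. In particular, $D$ is a finite sum of non-negative terms.
\item[(b)] If $v\in[v_a,w]$ then $\pr_w(a)=\pr_w(v)$ and $s_w(a)=0$.
\end{enumerate}

\begin{lemma}\label{triple}
Let $a,b,c$ be three labels.
\begin{enumerate}
\item Apart from at most six \emph{exceptional} points $v$, the three depths at $v$ vanish, and either the three numbers $\delta_v$ vanish or two of the projections coincide.
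\item $D(a,b)\le D(a,c)+D(c,b)+12$.
\item Suppose that $c=(v,\xi,s)$ and $0<s=\delta_v(a,c)\le\delta_v(a,b)$. Then $D(a,c)+D(c,b)\le D(a,b)+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Exclude $v_a,v_b,v_c$ and, for each corner of the triangle they span, the last common point of the two sides issuing from it. Suppose for instance that $\delta_v(a,b)>0$ at another point $v$. Up to exchanging $a$ and $b$, we have $d_v(a,c)\ge\pi$. The two sides issuing from $v_a$ pass through $v$ and continue together, so $\pr_v(b)=\pr_v(c)$.

(2) Each term of $D$ satisfies the triangle inequality with an error at most 2, and with no error if $v$ is not exceptional.

(3) We have $v\in[v_a,v_b]$. The terms indexed by points outside this segment vanish. At a point $w\ne v$ of the segment, $c$ has the same projection and depth as $a$ or as $b$, so the terms on both sides agree. At $v$, the difference is $2\delta_v(c,b)-2\delta_v(a,b)\le2$.
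\end{proof}

\subsection{Clusters}
Fix numbers $t>\Lambda>1$ and set $\Theta=4\pi2^t$. We call $t$ the \emph{level}.

\begin{definition}
Let $\tau$ be a finite set of labels. A point $v$ is \emph{ambiguous} for $\tau$ if the relation $\delta_v(a,b)<t$ is not transitive on $\tau$. If there is no such point, $\tau$ is \emph{unambiguous}. In this case, for each $v$, the relation divides the labels with $s_v(a)<t$ into \emph{$v$-classes}. The unambiguous sets are the simplices of a simplicial complex $K$. We say that $\tau$ is \emph{regular} if, for all $v$ and all $a,a',b\in\tau$,
$$\delta_v(a,a')<t\le\delta_v(a,b)\ \Longrightarrow\ \delta_v(a,a')\le t-\Lambda.$$
\end{definition}

\begin{lemma}\label{regular}
A regular set is unambiguous. Any set $\tau$ has at most $6|\tau|^3$ ambiguous points, and the levels $t>\Lambda$ at which it is not regular have measure at most $6\Lambda|\tau|^3$.
\end{lemma}

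\begin{proof}
If $\delta_v(a,a')$ and $\delta_v(b,a')$ are less than $t$ and $\delta_v(a,b)\ge t$, regularity gives $\delta_v(a,b)\le t-\Lambda+1$, which is absurd. At a non-exceptional point, the three numbers $\delta_v$ of a triple have the form $0,s,s$. So a triple can only violate transitivity or regularity at one of its exceptional points. In the second case, $t$ lies in an interval of length $\Lambda$ determined by the triple and the point.
\end{proof}

As $G$ acts freely on the cone points, we can choose equivariantly a label $v^*=(v,\xi_v,t)$ for each $v$. Let $\tau^+$ be obtained from $\tau$ by adding $v^*$ for every ambiguous $v$. This operation preserves inclusions.

\begin{lemma}\label{contractible}
If $\tau\ne\emptyset$, the full subcomplex $K[\tau^+]$ is contractible.
\end{lemma}

\begin{proof}
If $v$ is ambiguous, there are $a,b\in\tau$ of depth less than $t$ at $v$ with $d_v(a,b)\ge4\pi$. By (a) and (b), at any $w\ne v$ the label $v^*$ has the same projection and depth as $a$ or as $b$. At $v$, it is related to no label. So $\tau^+$ has no new ambiguous points.

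We now prove by induction that $K[\tau']$ is contractible whenever $\tau'\ne\emptyset$ contains $v^*$ for each of its ambiguous points. If there are none, $K[\tau']$ is a simplex. Otherwise, choose ambiguous points $v,w_0$ at maximal distance, and $a,b$ as above. If $v$ is not the only ambiguous point, we may suppose $d_v(a,w_0)\ge2\pi$. Any ambiguous $w\ne v$ satisfies $d_v(w_0,w)<\pi$ by maximality, hence $d_v(a,w)\ge\pi$. So $a\ne w^*$, and $a$ and $v^*$ have the same projection and depth at $w$. It follows in all cases that a simplex containing $a$ remains a simplex when we add $v^*$. As $a\ne v^*$, the complex retracts by deformation onto $K[\tau'\setminus\{a\}]$, and the induction hypothesis applies.
\end{proof}

Labels are defined in the same way in $\widehat X$. In both spaces, we say that two labels are \emph{close} if $d_v(a,b)\le4\Theta$ for all $v$.

\begin{lemma}\label{lift}
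Suppose that $24\Theta<S$. If $a$ and $b$ are close, each lift of $a$ to $\widehat X$ is close to a unique lift of $b$, and these lifts have the same cone point if $v_a=v_b$. For three pairwise close labels, the three bijections between their lifts are compatible.
\end{lemma}

\begin{proof}
For existence, lift the segment $[v_a,v_b]$ step by step. At each of its cone points, including the ends, lift a shortest path in the link from $\pr_v(a)$ to $\pr_v(b)$. The result is a geodesic with the same distances in the links, and all other distances are less than $\pi$.

For uniqueness and compatibility, it suffices to show that two lifts of the same label coincide if all their distances in links are at most $12\Theta$. Distances less than $S/2$ are preserved by the coverings of links. So the segment joining the two lifts projects to a geodesic of $X$ with equal ends, and is therefore a point. The two directions at this point have the same image and are at distance less than $S/2$, so they are equal.
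\end{proof}

\section{Almost minimal sets}

Until the last step of Section \ref{estimate}, $M=\HH^3/\Pi$ is a closed oriented hyperbolic manifold with injectivity radius at least 10. A map $f:M\to P$ is given, and $\Pi$ acts on $X$ and on the labels through $f_*$.

\subsection{A discrete perimeter}
Given $0<r<1/10$, let $I\subset\HH^3$ be the preimage of a maximal $r^2$-separated subset of $M$. Denote by $V_i$ the Voronoi cell of $i\in I$ and set $V_A=\bigcup_{i\in A}V_i$. Let $J(y,y')$ be the indicator function of $d(y,y')<r$, multiplied by the constant, of order $r^{-4}$, for which
$$\int J(y,y')\,|\langle e,\exp_y^{-1}y'\rangle|\,dy'=1$$
for all unit vectors $e$ at $y$. Let $J_{ij}$ be the integral of $J$ over $V_i\times V_j$. For $x\in\HH^3$ and a function $g$ on $I_x=I\cap B(x,4)$, set
$$\cut(g)=\sum_{i,j\in I_x}J_{ij}|g_i-g_j|,$$
and write $\cut(A)=\cut(1_A)$. We have $\cut(A\cap A')+\cut(A\cup A')\le\cut(A)+\cut(A')$ and the coarea formula $\cut(g)=\int\cut(\{g>s\})\,ds$.

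A set $A\subset I_x$ is \emph{almost minimal} if $\cut(A)\le\cut(A')+r$ whenever $A$ and $A'$ agree outside $B(x,3)$. A \emph{minimizer} is a subset of $B(x,2)$ which minimizes perimeter under compactly supported changes. The next lemma is a version of the classical convergence of nonlocal perimeters, compare \cite{Po}.

\begin{lemma}\label{limit}
For every $\eta>0$ there is an $r$, depending only on $\eta$, with the following property. For any three disjoint almost minimal sets $A_k\subset I_x$, there are disjoint minimizers $E_k$ such that the symmetric difference of $E_k$ and $V_{A_k}\cap B(x,2)$ has volume at most $\eta$.
\end{lemma}

\begin{proof}
Fix $x$ and consider a sequence of nets and of almost minimal sets $A$, with $r\to0$. It suffices to show that $e_r=1_{V_A}$ subconverges in $L^1(B(x,2))$ to a minimizer. Let $\chi,g$ be smooth functions with values in $[0,1]$, with $\chi$ compactly supported in $B(x,3)$. By the coarea formula, we may compare $1_A$ with the restriction of $\chi g+(1-\chi)1_A$ to $I_x$. As the cells have diameter at most $2r^2$, we obtain
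\begin{equation}\label{compare}
\iint\chi(y)J(y,y')|e_r(y)-e_r(y')|\le\int\chi|\nabla g|+\int|\nabla\chi|\,|g-e_r|+O(r).
\end{equation}
Taking $g=0$, we see that the mollifications of $e_r$ at scale $r/2$ are locally bounded in $BV$ and are $O(r)$-close to $e_r$ in $L^1_{\rm loc}$. Hence $e_r$ subconverges in $L^1_{\rm loc}(B(x,3))$ to some $1_E$.

The lower limit of the left side of \eqref{compare} is at least $\int\chi|\nabla1_E|$. Indeed, fix $c>0$, replace $\chi$ by $(\chi-c)_+$, and average $e_r$ over the isometries near the identity, using a smooth density. By convexity this does not increase the left side. The averages converge in $C^2$, so we can pass to the limit, then shrink the density and let $c\to0$.

Finally, take $\chi=1$ on $B(x,2)$ and let $g$ run through mollifications of a competitor of $E$. The limit of \eqref{compare} says that $E$ is a minimizer.
\end{proof}

\subsection{Minimizing the total variation}
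Choose an equivariant family of labels $(a_i)_{i\in I}$ whose energy
$$\sum_{(i,j)\in(I\times I)/\Pi}J_{ij}\,D(a_i,a_j)$$
is within 1 of the infimum. This choice does not depend on the level. Set $\tau_x=\{a_i,\ i\in I_x\}$, and call $x$ \emph{good} if $\tau_x$ is regular.

\begin{proposition}\label{sheets}
There is a $\Lambda$, depending only on $r$, such that for any level $t>\Lambda$, any good point $x$ and any $v$, the preimage $A\subset I_x$ of a $v$-class of $\tau_x$ is almost minimal.
\end{proposition}

\begin{proof}
We may suppose $A\ne I_x$. Let $B$ be $A$ or $I_x\setminus A$. Pick $i_0\in A$ and set $c=(v,\pr_v(a_{i_0}),s)$, where $s=t$ in the first case and $s=t-\Lambda$ in the second. By regularity, $\delta_v(a_i,a_{i_0})\le t-\Lambda$ for $i\in A$. Hence $D(a_i,c)\ge\Lambda$ for $i\in B$, and Lemma \ref{triple}(3) gives
\begin{equation}\label{between}
D(a_i,c)+D(c,a_j)\le D(a_i,a_j)+2\quad\text{for }i\in B,\ j\in I_x\setminus B.
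\end{equation}
Let $B'$ minimize $\cut$ among the subsets of $B$ which agree with $B$ outside $B(x,3)$. Set $g_i=D(a_i,c)1_B(i)$ and $g'=g1_{B'}$. For $u\ge0$, the set $B_u=\{g>u\}$ satisfies $\cut(B_u\cup B')\ge\cut(B')$, hence $\cut(B_u\cap B')\le\cut(B_u)$. As $B_u=B$ for $u<\Lambda$, the coarea formula gives
$$\cut(g')\le\cut(g)-\Lambda\big(\cut(B)-\cut(B')\big).$$
Define a new equivariant family $(a'_i)$ by replacing $a_i$ with $c$ for $i\in B\setminus B'$. For all $i,j\in I_x$ we have
$$D(a'_i,a'_j)-D(a_i,a_j)\le|g'_i-g'_j|-|g_i-g_j|+12.$$
Indeed, we may suppose $i\in B\setminus B'$, and we use Lemma \ref{triple}(2) if $j\in B$ and \eqref{between} if $j\notin B$. The energy cannot drop by more than 1, so
$$\Lambda\big(\cut(B)-\cut(B')\big)\le1+12\sum_{i,j\in I_x}J_{ij}.$$
The right side is bounded in terms of $r$, and we choose $\Lambda$ so that $\cut(B)-\cut(B')\le r/2$. For any competitor $A'$, both $\cut(A\cap A')$ and $\cut(A\cup A')$ are then at least $\cut(A)-r/2$. Hence $\cut(A')\ge\cut(A)-r$.
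\end{proof}

\section{Cutting the manifold}

Fix $0<\sigma<1/10$ and a finite set $\mathcal T\subset(0,1/100)$. Set $\eta=\min\mathcal T$, and take $r$ and $\Lambda$ from Lemma \ref{limit} and Proposition \ref{sheets}. Fix a level $t>\Lambda$ with $24\Theta<S$. A constant is called \emph{uniform} if it depends only on $\sigma$ and $\mathcal T$, and not on $W,M,f$ or $t$.

Choose once and for all a smooth convex function $\Phi$ which vanishes on $(-\infty,2]$, equals $e^{-1/(s-2)}$ just after 2, and equals $s-3$ for $s\ge4$. Then $0\le\Phi'\le1$, and $\Phi'+\Phi''\le C\Phi^{1/2}$ for some constant $C$. Set $\Phi_\theta(s)=\theta\Phi(s/\theta)$.

\subsection{Smoothing the labels}
Fix a smooth function $\varphi\ge0$ on $[0,\infty)$ which is positive exactly on $[0,1)$. Let $\varphi_\sigma$ be the kernel $\varphi(d(y,y')^2/\sigma^2)$, normalized to have integral 1. For $y\in\HH^3$, let $p^0(y)$ be the probability measure on labels obtained by giving to $a_i$ the mass $(\varphi_\sigma*1_{V_i})(y)$. We view the points of $K$ as probability measures too. If $p$ is a family of measures and $U$ is a set of labels, then $p(U)$ denotes the mass of $U$, as a function on $\HH^3$.

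\begin{proposition}\label{smooth}
There are an equivariant map $p:\HH^3\to K$ and uniform constants $\lambda,\kappa>0$ such that:
\begin{enumerate}
\item On each ball of radius $\lambda$, $p$ takes values in a single simplex of uniformly bounded dimension, and it is uniformly bounded in each $C^k$.
\item If $x$ is good, then on $B(x,1)$ the measure $p$ is supported in $\tau_x$, and $\|p(U)-p^0(U)\|_{C^3}\le\eta$ for all $U$.
\item For all $\theta\in\mathcal T$ and all disjoint sets of labels $U,U'$, the function
$$F_{U,U'}=p(U)-p(U')-\Phi_\theta\big(1-p(U)-p(U')\big)$$
satisfies $|F_{U,U'}|+|\nabla F_{U,U'}|\ge\kappa$.
\end{enumerate}
\end{proposition}

\begin{proof}
The functions $\varphi_\sigma*1_{V_i}$ define a map to the complex whose simplices are the subsets of $I$ of diameter at most 1. By Lemma \ref{contractible} and induction on skeleta, we map this complex equivariantly to $K$. A simplex with set of labels $\tau$ is sent into $K[\tau^+]$, affinely if $\tau$ is unambiguous. The complexes $K[\tau^+]$ have uniformly bounded size, hence uniformly Lipschitz contractions. So we obtain a uniformly Lipschitz map $p^1:\HH^3\to K$ whose supports have cardinality at most a uniform $n_0$. It equals $p^0$ on $B(x,3)$ when $x$ is good.

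Let $p^2$ be the normalization of the family $\varphi_\lambda*(p^1(\{a\})-1/2n_0)_+$. For $\lambda$ uniformly small, the support of $p^2$ on $B(y,\lambda)$ lies in the support of $p^1(y)$. Take an invariant cutoff $\chi$ with bounded derivatives, equal to 1 within distance 1 of the good points and to 0 beyond distance 2. Then $\chi p^0+(1-\chi)p^2$ satisfies (1), and satisfies (2) with no error.

We get (3) by a perturbation, globalized as in \cite{Do}. Consider a map from a ball to a simplex, multiply the mass of each label $a$ by $e^{\zeta_a}$, and normalize. Write $u=p(U)$, $u'=p(U')$ and $h=1-u-u'$. At a zero of $F_{U,U'}$ we have $0<u<1$, and the derivative in the direction $\zeta=1_U$ is
$$u(1-u+u')+uh\,\Phi_\theta'(h)>0.$$
By Sard's theorem, all the $F_{U,U'}$ vanish transversely for almost every $\zeta$. The maps satisfying (1) form a precompact family. So for each $c>0$ there is a $c'>0$ such that, for any such map, some $\zeta$ with $|\zeta|\le c$ achieves (3) with constant $c'$ on the concentric ball of radius $\lambda/2$.

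Cover $M$ by balls of radius $\lambda/2$ whose doubles fall into a bounded number of families of disjoint balls. Treat the families one after the other, cutting off $\zeta$ in the doubled balls. At each step, take $c$ small enough to keep (2) and to keep at least half of each transversality constant already obtained.
\end{proof}

\subsection{The cut}
Let $m_v(y)$ be the largest mass of a $v$-class of the support of $p(y)$, or 0 if there is no class. These functions are uniformly Lipschitz, and locally all but finitely many equal 1. Consider the invariant open set
$$O=\{y\in\HH^3,\ m_v(y)>1/2\text{ for all }v\}.$$
Take $y\in O$ and an unambiguous set $\tau$ containing the support of $p(y)$. Let $A_v\subset\tau$ be the \emph{majority class}, that is, the $v$-class of mass greater than $1/2$, and set $U_v=\tau\setminus A_v$. We call $p(U_v)$ the \emph{mass} of $v$. A point $w\ne v$ \emph{hides} $v$ if $d_w(v,a)\ge\pi$ for all $a\in A_w$. A point which is not hidden is \emph{visible}.

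\begin{lemma}\label{visible}
Each $U_v$ is contained in $U_w$ for some visible $w$. The sets $U_v$ for $v$ visible are pairwise disjoint. The visible points of positive mass do not depend on $\tau$.
\end{lemma}

\begin{proof}
If $w$ hides $v$, then $w\in[v_a,v]$ for all $a\in A_w$. By (b), $A_w$ lies in one $v$-class, so $A_w\subset A_v$. In a sequence of points each hiding the previous one, the majority classes have a common element $a$, and the points move strictly towards $v_a$ along a segment. So the sequence stops, which proves the first claim.

Let $v\ne w$ be visible and let $c\in U_w$. There is $a\in A_w$ with $d_w(v,a)<\pi$. As $\delta_w(a,c)\ge t$, either $v_c=w$ or $d_w(a,c)\ge\Theta$. In both cases $w\in[v_c,v]$. If also $c\in U_v$, we get $v\in[v_c,w]$, which is impossible.

Finally, a point which is visible for the support of $p(y)$ is visible for $\tau$. For points of positive mass, the converse follows from the first two claims.
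\end{proof}

Let $u_1\ge u_2$ be the two largest masses of visible points, completed by zeros if necessary, and set $h=1-u_1-u_2$. These are continuous invariant functions on $O$. One should think of $O$ as a union of regions bounded by sheets, and of $h$ as measuring the thickness of these regions.

Fix $\theta\in\mathcal T$. Where $h<6\theta$, exactly two visible points have mass near $1/2$. There, $h=1-p(U)-p(U')$ is smooth, and $z=p(U)-p(U')$ is defined up to sign. By Proposition \ref{smooth}(3), the set $\{z=0,\ h<2\theta\}$ is a smooth surface. Choose a regular value $h_0\in(\theta,2\theta)$ of $h$ on this surface. For a very small $\mu>0$, which will tend to 0 at the end, set
$$\widetilde\Omega=\{y\in O,\ \ h\ge h_0,\ \ u_1-u_2\le\Phi_\theta(h)+\mu\},\qquad\Omega=\widetilde\Omega/\Pi.$$
On $\widetilde\Omega$ we have $1-2u_1\ge h-\Phi_\theta(h)-\mu\ge\theta/2$. So $\widetilde\Omega$ stays at a uniform distance from the complement of $O$, and $\Omega$ is compact. Near a boundary point, it is described by
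\begin{equation}\label{local}
\begin{cases}h\ge h_0\text{ and }|z|\le\Phi_\theta(h)+\mu&\text{if }h<6\theta,\\F_{U,\emptyset}=2p(U)-1+3\theta\le\mu&\text{if }h>4\theta.\end{cases}
\end{equation}
Hence $\Omega$ is a submanifold of $M$ with corners. Its \emph{vertical} boundary $\{h=h_0,\ |z|\le\mu\}$ is an interval bundle over a union of circles. On its \emph{horizontal} boundary $\{u_1-u_2=\Phi_\theta(h)+\mu\}$ we have $1-2u_1\le3\theta$, and $u_1$ is the mass of a unique visible point $v(y)$, which is locally constant.

\begin{proposition}\label{degree}
The vertical boundary consists of annuli. Let $N$ be obtained from $\Omega$ by attaching a handle $D^2\times[-\mu,\mu]$ along each of them. Then there is a map $(N,\partial N)\to(W,\partial W)$ of total degree $\deg f$. In particular, the double of $N$ satisfies $v_3\|DN\|\ge2|\deg f|\vol(W)$.
\end{proposition}

\begin{proof}
Call a label $b$ \emph{central} at $y\in O$ if $d_w(a,b)\le2\Theta$ for all $w$ and all $a$ in the majority $w$-class of the support of $p(y)$. Suppose that $\tau$ supports $p$ near $y$, that $v$ is visible and that $a\in A_v$. Then $(v,\pr_v(a),0)$ is central at all points near $y$, because $w$-classes have $d_w$-diameter less than $\Theta$. Two central labels are close, so by Lemma \ref{lift} a lift of one of them to $\widehat X$ determines lifts of all the others. These systems of lifts form a covering of $O$, on which the fibre product $\Pi\times_G\Gamma$ acts freely with quotient $O/\Pi$. We get a flat bundle over $O/\Pi$ with fibre $\widetilde W$ and structure group $\Gamma$. Each visible point of positive mass has a locally constant lift to $\widehat X$, and so singles out a boundary plane of the fibre.

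The holonomy along a vertical component preserves a pair of cone points of $\widehat X$. Its square fixes the segment between them, hence is trivial. As $\Gamma$ is torsion-free, the holonomy is trivial and the component is an annulus. Since $\widetilde W$ and its boundary planes are contractible, the bundle has a section over $\Omega$ which lies in the plane of $v(y)$ along the horizontal boundary and which, on each annulus, is a smooth function of $z$ alone. This section defines a map $\Omega\to W$. It extends to a map $f_N:(N,\partial N)\to(W,\partial W)$ sending each handle to an arc.

Let us compute the degree. Collapsing the boundary planes to cone points and projecting to $X$, we get an equivariant map $f_1:\widetilde\Omega\to X$, equal to $v(y)$ on the horizontal boundary. Call $v$ \emph{active} at $y$ if $m_v(y)<3/5$. Outside the interior of $\widetilde\Omega$, there is always an active point. We claim that the active points lie on a segment. Otherwise there are three of them, $v,v',v''$, none lying between the other two. The labels $a$ such that $v\notin[v_a,v']\cap[v_a,v'']$ have depth 0 at $v$ and mutual distances $d_v<3\pi$, so they lie in one $v$-class. Hence the labels with $v\in[v_a,v']\cap[v_a,v'']$ have total mass greater than $2/5$. The same holds for $v'$ and $v''$, and the three sets are disjoint, a contradiction.

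Outside the interior of $\widetilde\Omega$, let $f_0(y)\in X$ be the barycentre of the cone points with weights $(3/5-m_v(y))_+$. It lies on the segment spanned by the active points. We now join $f_1$ to $f_0$ along $\partial\widetilde\Omega$. First straighten, with fixed ends, the arcs which are the images of the annuli. Then use the geodesic homotopy, which stays in the segment spanned by the active points. Inserting these homotopies in a collar gives an equivariant map $\HH^3\to X$, hence a map $M\to P$ homotopic to $f$. It sends the complement of $\Omega$ into a countable union of Lipschitz arcs and discs. Computing degrees at a generic point of $P$ gives $\deg f_N=\deg f$. The last assertion follows by doubling $f_N$.
\end{proof}

\section{The volume estimate}\label{estimate}

\subsection{Extending the mean curvature}
We use the following theorem, which rests on Perelman's work \cite[Theorem 7.2]{AST}: a compact Riemannian 3-manifold $N$ with scalar curvature $R\ge-6$ and minimal boundary satisfies $v_3\|DN\|\le2\vol(N)$. If $\nu$ is the outward normal and $H=\dv\nu$, we call $-H\nu$ the mean curvature vector of the boundary.

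\begin{lemma}\label{yamabe}
Let $N$ be a compact oriented Riemannian 3-manifold and let $Y$ be a vector field equal to the mean curvature vector along $\partial N$. Then
$$v_3\|DN\|\le2\int_N(q/6)^{3/2},\qquad q=\big(-R+2\dv Y+\tfrac12|Y|^2\big)_+.$$
\end{lemma}

\begin{proof}
We may suppose that $N$ is connected. The divergence theorem for $u^2Y$ gives
$$\mathcal Q(u):=\int_N(8|\nabla u|^2+Ru^2)+2\int_{\partial N}Hu^2\ \ge\ -\int_Nqu^2\ \ge\ -\|q\|_{3/2}\|u\|_6^2.$$
If $\mathcal Q\ge0$, its first eigenfunction gives a conformal metric with $R\ge0$ and minimal boundary. Scaling it down, we get $\|DN\|=0$. Otherwise, by the negative case of the Yamabe problem with boundary \cite{Es}, some conformal factor $u^4$ gives $R=-6$ and minimal boundary. The new volume $V=\int u^6$ satisfies $-6V=\mathcal Q(u)\ge-\|q\|_{3/2}V^{1/3}$, so $V\le\int(q/6)^{3/2}$.
\end{proof}

Call a vector field on an open part of $\widetilde\Omega$ \emph{admissible} if it equals the mean curvature vector along the horizontal boundary, and set
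$$e(Y)=|\nabla Y|^{3/2}+|Y|^{3/2}+|Y|^3.$$
Admissible fields can be patched with a partition of unity. If the partition has bounded gradients and multiplicity, this multiplies the total integral of $e$ by at most a constant. For a function $F$ with $n=\nabla F/|\nabla F|$, we write $\MC[F]=-(\dv n)n$ for the mean curvature vector of its level sets.

In a thin region $\{|z|\le\psi+\mu\}$, where $\psi=\Phi_\theta(h)$, we will use the admissible field
\begin{equation}\label{thin}
Y=\chi\,\MC[z-\psi]+(1-\chi)\,\MC[z+\psi],\qquad\chi=\frac12+\frac{z}{2(\psi+\mu)}.
\end{equation}
Suppose that $z$ and $\psi$ are bounded in $C^3$, that $|\nabla z|$ is bounded below and that $|\nabla\psi|\le\frac12|\nabla z|$. With constants depending only on these bounds, we then have
\begin{equation}\label{thinbound}
|Y|\lesssim1,\qquad|\nabla Y|\lesssim1+\frac{|\nabla\psi|+|\nabla^2\psi|}{\psi+\mu}.
\end{equation}

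\begin{lemma}\label{crude}
There is a uniform constant $C_*$ such that, for every $x$ and every small $\mu$, the set $\widetilde\Omega\cap B(x,1)$ carries an admissible field with $|Y|\le C_*$ and $\int e(Y)\le C_*$.
\end{lemma}

\begin{proof}
All constants in this proof are uniform. Away from the horizontal boundary we take $Y=0$. So it suffices to work in a ball of uniformly small radius centred on this boundary. By the choice of $\Phi$, we have $|\nabla\psi|+|\nabla^2\psi|\lesssim\psi^{1/2}$ where $h<6\theta$. Fix a small $c>0$.

If $\psi\le c$ at the centre, then $z$, $\psi$ and $\nabla\psi$ are small on the ball, and Proposition \ref{smooth}(3) gives $|\nabla z|\ge\kappa/2$. By \eqref{thinbound}, the field \eqref{thin} satisfies $|\nabla Y|\lesssim(\psi+\mu)^{-1/2}\le|z|^{-1/2}$, and the integral of $|z|^{-3/4}$ is bounded.

If $\psi>c$ at the centre, then $u_1-u_2>c/2$ on the ball. By \eqref{local}, the horizontal boundary lies there in a single level set $\{F_{U,U'}=\mu\}$, with $|\nabla F_{U,U'}|\ge\kappa/2$. We take $Y=\MC[F_{U,U'}]$.
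\end{proof}

\subsection{Near a good point}
From now on, $C$ denotes a universal constant and $C_\sigma$ a constant depending only on $\sigma$.

We recall the regularity theory of minimizers, see \cite[\S37]{Si}. In a ball of universal radius around any of its boundary points in $B(x,1)$, a minimizer is the region under a minimal graph with universal $C^k$ bounds. Two disjoint minimizers whose boundaries pass very near $x$ thus have almost opposite normals. Hence there is a universal $\ell<1/100$ with the following property. In a family of disjoint minimizers, at most two meet $B(x,\ell)$. Unless one of them contains this ball, there are normal coordinates $(\bar y,y_3)$ at $x$ in which they are given, for $|\bar y|,|y_3|<10\ell$, by
$$E_-=\{y_3<\gamma_-(\bar y)\},\qquad E_+=\{y_3>\gamma_+(\bar y)\},\qquad|\gamma_\pm|\le2\ell,$$
with universal bounds on $\gamma_\pm$ in each $C^k$. One or both may be absent. If both are present, let $\beta\ge0$ be the infimum of $\gamma_+-\gamma_-$ for $|\bar y|<9\ell$. By the Harnack and Schauder estimates, each $C^k$ norm of $\gamma_+-\gamma_-$ on this disc is at most a universal multiple of $\beta$. Set $u^0_\pm=\varphi_\sigma*1_{E_\pm}$.

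\begin{lemma}\label{mollify}
For small $\sigma$, the following holds in the box $|\bar y|,|y_3|<5\ell$.
\begin{enumerate}
\item Where $|u^0_\pm-\frac12|\le\frac14$, we have $\pm\partial_3u^0_\pm\ge1/(C\sigma)$. The set $\{u^0_\pm=\frac12\}$ is the graph of a function $g_\pm$, and its mean curvature vector $\MC_\pm(\bar y)$ has $C^1$ norm at most $C\sigma$.
\item If both sets are present, then $g_+-g_-\ge\beta/2$ and $|\MC_+-\MC_-|\le C\sigma\beta$. The function $1-u^0_+-u^0_-$ has $C^3$ norm at most $C_\sigma\beta$, and is at least $\beta/C_\sigma$ wherever $u^0_+$ or $u^0_-$ is within $\frac1{10}$ of $\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\beta>0$; in the other cases we simply omit the parameter $s$. The family $\gamma(\bar y,s)=\gamma_-+s(\gamma_+-\gamma_-)/\beta$, for $s\in[0,\beta]$, has universal $C^k$ bounds and satisfies $\partial_s\gamma\ge1$. Convolve the region under $\gamma(\cdot,s)$ with $\varphi_\sigma$, and evaluate the result at $(\bar y,\gamma(\bar y,s)+\sigma\zeta)$. Write the variable of integration as
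$$\big(\bar y+\sigma\bar\xi,\ \gamma(\bar y+\sigma\bar\xi,s)+\sigma\xi_3\big),\qquad\xi_3<0.$$
We see that the value is a smooth function of $(\bar y,s,\zeta,\sigma)$ up to $\sigma=0$, with universal bounds. It equals 0 or 1 for $|\zeta|\ge C$. At $\sigma=0$, it is the convolution of a Euclidean half-space with a radial kernel. It then equals $\frac12$ exactly for $\zeta=0$, and its $\zeta$-derivative is bounded away from 0 where it lies in $[\frac15,\frac45]$.

By the implicit function theorem, the level $\frac12$ is a graph $g(\bar y,s)$ with $\|g-\gamma\|_{C^4}\le C\sigma$ in the variables $(\bar y,s)$. So the mean curvature vectors of $g(\cdot,s)$ and $\gamma(\cdot,s)$ differ by at most $C\sigma$ in $C^1$, in the same variables. As the second one vanishes for $s=0$ and $s=\beta$, we get the estimates on $g_\pm$ and $\MC_\pm$. The last assertion holds because $1-u^0_+-u^0_-$ is the convolution of a slab of thickness between $\beta$ and $C\beta$.
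\end{proof}

\begin{proposition}\label{fine}
Suppose that $\sigma$ is small and that $\theta$ is small in terms of $\sigma$. If $x$ is good, then $\widetilde\Omega\cap B(x,\ell/4)$ carries an admissible field with $|Y|\le C_\sigma$ and
$$\int e(Y)\le C\sigma^{3/2}+C_\sigma\int_{O\cap B(x,1)\cap\{h\ge\theta/2\}}(\theta/h)^{3/2}.$$
\end{proposition}

\begin{proof}
Divide $O\cap B(x,1)$ into disjoint open \emph{cells} according to the family $(A_v)$ of majority classes in $\tau_x$. We define $Y$ separately in each cell. The sets $U_v$ of the visible points of a cell are disjoint, and their preimages in $I_x$ are almost minimal by Proposition \ref{sheets}. Apply Lemma \ref{limit} to the three preimages occupying the largest volumes in $B(x,\ell)$, adding empty sets if necessary. If one of the minimizers contains $B(x,\ell)$, the cell misses $B(x,\ell/2)$. Otherwise we obtain at most two sets $E_\pm$ as above. Recall that $\eta\le\theta$. On $B(x,\ell/2)$, the corresponding masses $u_\pm$ satisfy
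$$\|u_\pm-u^0_\pm\|_{C^3}\le C_\sigma\theta,$$
and all other visible points have mass at most $C_\sigma\theta$. If both sets are absent, there is no horizontal boundary and we take $Y=0$. Let $C'_\sigma$ be a large constant.

\smallskip
\emph{First case: $\beta\ge C'_\sigma\theta$, or only one set is present.} By Lemma \ref{mollify}, we have $h>4\theta$ at the points of the cell where $u_1\ge\frac12-2\theta$. So in this cell $\widetilde\Omega$ is bounded by the level sets $u_\pm=(1-3\theta+\mu)/2$. These are graphs which are $C_\sigma\theta$-close to $g_\pm$ in $C^3$. If there are two of them, their vertical distance is at least $\beta/4$, and we interpolate their mean curvature vectors linearly in $y_3$. Lemma \ref{mollify} gives
$$|Y|\le C\sigma+C_\sigma\theta,\qquad|\nabla Y|\le C\sigma+C_\sigma\theta/\beta.$$
As $\theta\le h\le C_\sigma\beta$ on $\widetilde\Omega$, we get $e(Y)\le C\sigma^{3/2}+C_\sigma(\theta/h)^{3/2}$. If there is only one graph, we take $Y$ independent of $y_3$ and get the same bound.

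\smallskip
\emph{Second case: $\beta<C'_\sigma\theta$.} The function $1-u_+-u_-$ has $C^3$ norm at most $C_\sigma\theta$. In the cell, $u_+$ and $u_-$ are therefore the two largest masses, so this function is $h$. The function $z=u_+-u_-$ satisfies $|z|<h$ in the cell, and $1/C_\sigma\le\partial_3z\le C_\sigma$ wherever $|z|\le\frac1{10}$. Moreover $\|\psi\|_{C^3}\le C_\sigma\theta$ and $|\nabla\psi|+|\nabla^2\psi|\le C_\sigma(\theta\psi)^{1/2}$. By \eqref{thinbound}, the field \eqref{thin} satisfies
$$e(Y)\le C_\sigma(\theta/|z|)^{3/4}.$$
Consider a vertical line which meets $\widetilde\Omega\cap B(x,\ell/4)$ in this cell. The integral of $e(Y)$ along it is at most $C_\sigma\theta$. The segment $\{|z|\le\theta/4\}$ of this line has length at least $\theta/C_\sigma$. It lies within $C_\sigma\theta$ of a point where $h\ge\theta$, so that $\theta/2\le1-u_+-u_-\le C_\sigma\theta$ on it. Hence all the sets $U_v$ of the cell have mass less than $\frac12$ there, which means that the segment lies in the cell. The integral of $(\theta/h)^{3/2}$ along the segment is at least $\theta/C_\sigma$.

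\smallskip
We conclude by integrating in $\bar y$ and summing over the cells.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}
Choose a small $\sigma$, then $\theta_0$ small in terms of $\sigma$, and set $\mathcal T=\{2^{-j}\theta_0,\ 1\le j\le m\}$ for a large integer $m$. This determines $r$, $\Lambda$, $C_*$ and a bound $n_1$ for the cardinality of the sets $I_x$. Set $T=\log_2(S/96\pi)$, so that $24\Theta<S$ for $t<T$, and suppose $T>\Lambda$.

Take a maximal $\ell/10$-separated subset of $M$. It has at most $C\vol(M)$ points. By Lemma \ref{regular}, there is a level $t\in(\Lambda,T)$ at which the proportion of these points which are not good is at most $6\Lambda n_1^3/(T-\Lambda)$. Construct $p$ at this level. The set $O$ and the function $h$ do not depend on the choice of $\theta\in\mathcal T$, and the sum of $(\theta/h)^{3/2}$ over the $\theta\in\mathcal T$ with $\theta\le2h$ is at most $C$. So we can choose $\theta$ with
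$$\int_{(O\cap\{h\ge\theta/2\})/\Pi}(\theta/h)^{3/2}\le\frac Cm\vol(M).$$
Patching the fields of Proposition \ref{fine} and Lemma \ref{crude}, we obtain an admissible field on $\Omega$ with $\int_\Omega e(Y)\le\epsilon'\vol(M)$, where
$$\epsilon'=C\sigma^{3/2}+\frac{C_\sigma}{m}+\frac{CC_*\Lambda n_1^3}{T-\Lambda}.$$
This is as small as we wish if we choose $\sigma$, then $m$, then $S_0$.

Near the circles $\{z=0,\ h=h_0\}$, the functions $h$ and $z$ are part of a coordinate system. Using it, we extend the metric and the coordinate $z$ over the handles, independently of $\mu$. There the boundary of $N$ is $\{z=\pm\mu\}$. With a fixed cutoff supported in the handles and in $\{h<2\theta\}$, we patch $Y$ with $\MC[z]$. The region concerned has volume $O(\mu)$, and $|Y|$ is bounded independently of $\mu$. As $R=-6$ on $\Omega\subset M$, Proposition \ref{degree}, Lemma \ref{yamabe} and Minkowski's inequality give, when $\mu\to0$,
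$$|\deg f|\vol(W)\le\big(1+C\epsilon'^{\,2/3}\big)^{3/2}\vol(M).$$
This proves the theorem when $M$ is hyperbolic with injectivity radius at least 10. By residual finiteness, every closed hyperbolic manifold has such a finite cover, so the theorem holds for all of them.

Finally, let $M$ be arbitrary. As $P$ is aspherical, both sides are additive under connected sum (before taking the absolute value of the degree), so we may suppose that $M$ is prime. Abelian subgroups of $G$ are cyclic. Hence the restriction of $f$ to each JSJ torus extends over a solid torus. Cut along these tori and glue the solid tori on both sides. Then $\deg f=\sum d_j$, where $d_j$ is the degree of a map to $P$ from a Dehn filling of the piece $M_j$. If $M_j$ is Seifert fibered, its filling has zero simplicial volume, so $d_j=0$ because $\|[P]\|_1>0$. If $M_j$ is cusped hyperbolic, give the cores of the filling a large orbifold order. The resulting orbifold is hyperbolic, with volume less than $\vol(M_j)$, see \cite[Chap.~5--6]{Th}. Applying the closed case to a finite manifold cover gives $\vol(M_j)\ge(1-\epsilon)|d_j|\vol(W)$. By geometrization, $v_3\|M\|$ is the sum of the volumes of the hyperbolic pieces, and the theorem follows. \qed

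\section{Extremal examples}

\subsection{Proof of Theorem \ref{T1}}\label{examples}
By Proposition \ref{upper}, it only remains to construct the examples. For $k\ge4$, consider the regular truncated hyperbolic tetrahedron with dihedral angles $\pi/k$, and the group generated by the reflections in its four hexagonal faces. A torsion-free orientation-preserving subgroup of finite index $n$ gives a manifold $W$ with totally geodesic boundary. It is tiled by $n$ truncated tetrahedra, with $2k$ around each edge, so $\chi(W)=-n(1-3/k)$. Miyamoto's inequality $\vol(W)\ge-v_8\chi(W)$, see \cite{Miy}, gives
$$\vol(W)\ge v_8n(1-3/k).$$
On the other hand, $P$ is glued from $n$ coloured tetrahedra, so $0<\|[P]\|_1\le n$.

Passing to finite covers preserves the collar and, by residual finiteness, makes $\sys(\partial W)$ arbitrarily large. So we may suppose that Theorem \ref{T3} applies. If $[P]=\sum\lambda_i(f_i)_*[M_i]$, then $\sum\lambda_i\deg f_i=1$, hence
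$$\|[P]\|_{\man}\ge(1-\epsilon)\frac{\vol(W)}{v_3}\ge(1-\epsilon)\Big(1-\frac3k\Big)\frac{v_8}{v_3}\,\|[P]\|_1.$$
We conclude by taking $k$ large and $\epsilon$ small, since $P$ is a classifying space for the torsion-free hyperbolic group $G$. \qed

\subsection{Proof of Theorem \ref{T2}}
Fix a large $k$, a manifold $W_0$ as in Section \ref{examples}, and a primitive closed geodesic $c_0$ in its interior. The corresponding cyclic subgroup is a centralizer in a residually finite group, hence is separable. Up to passing to a finite cover and shrinking the collar, we may thus suppose that $c_0$ is simple and misses the collar. Let $W\to W_0$ be a finite regular cover made of $n$ truncated tetrahedra, and let $c$ be a component of the preimage of $c_0$, of degree $m$ over $c_0$. By separability again, we can arrange both that Theorem \ref{T3} applies to $W$ and that $m/n$ is arbitrarily small.

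Let $Z$ be the complement in $P$ of a thin open tube around $c$, lifted from $W_0$. Let $g,h\in\pi_1(Z)$ be a meridian and a longitude of the torus $\partial Z$. This torus is null-homologous in $Z$, so $g$ and $h$ overcommute by \cite[Proposition 2.1]{LM}.

The space $Z$ is aspherical, by Kerckhoff's drilling argument (compare \cite{Ag}). Indeed, around $c$ the metric is $d\rho^2+\sinh^2\rho\,d\phi^2+\cosh^2\rho\,dl^2$. Extend $\sinh$ and $\cosh$ from the boundary of the tube to positive increasing convex functions defined down to $\rho=-\infty$. This gives a complete locally $\mathrm{CAT}(0)$ metric on $P\setminus c$.

Let $M$ be an overcommuting manifold for $(g,h)$. By asphericity, there is a map $M\to Z$ which is a homeomorphism on the boundary, and hence has degree $\pm1$. So a Dehn filling of $M$ maps to $P$ with degree $\pm1$, and Theorem \ref{T3} gives
\begin{equation}\label{last}
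\|M\|\ge(1-\epsilon)(1-3/k)\,n\,v_8/v_3.
\end{equation}

It remains to estimate $\|[g,h]\|$. We use two facts about a subcomplex with amenable fundamental group, see \cite{Gr,BBFIPP}. In degree at least 2, passing to relative homology preserves the seminorm. Moreover, the relative seminorm can be approached by cycles whose boundary has arbitrarily small norm. As $H_3(Z,\partial Z)\to H_2(\partial Z)$ is an isomorphism, these facts give
$$\|[g,h]\|=\|[Z,\partial Z]\|_1\ge\|[P]\|_1>0.$$

Fix a subdivision of the cone-off of $W_0$ in which the tube is a subcomplex. Fix also a subdivision operator $\mathrm{sd}$ and a chain homotopy $\mathfrak h$ from the identity to $\mathrm{sd}$, both carried by the original simplices, and lift them to $P$. Write the fundamental cycle with $n$ tetrahedra as $z_1+z_2$, where $z_1$ consists of the $O(m)$ tetrahedra meeting the closed tube around $c$. Then $\mathrm{sd}(z_1)-\mathfrak h(\partial z_1)+z_2$ is a fundamental cycle, and its last two terms miss the tube. Removing the simplices contained in the tube gives $\|[Z,\partial Z]\|_1\le n+O(m)$, with a constant depending only on $W_0$ and $c_0$. Together with \eqref{last}, this proves the theorem. \qed

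\end{document}
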